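# A Linear Bound for the Diameter and Curvature of Mean Curvature Flow in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a closed embedded surface, let $1/\mu(x)$ be the largest radius for which balls touch the surface at $x$ from both sides. We prove that mean curvature flow in $\mathbb R^3$ satisfies $\int_{M_t}\mu\le C\int_{M_0}\mu$, where $C$ depends only on bounds for the genus and the entropy. It follows that the intrinsic diameter, the $L^1$ norm of the second fundamental form and the length of the singular set, shown to be finite by Huang and Jiang, are at most $C\int_{M_0}\mu$. Thin tori attain these bounds up to the constant. We also bound the weak $L^3$ norm of the curvature, with an arbitrarily small loss in the exponent, and extend the estimates to flows through singularities.

## 1. Introduction

Let $\{M_t\}_{t\in[0,T)}$ be a smooth mean curvature flow of closed embedded surfaces in $\mathbb R^3$, with first singular time $T$. Haslhofer's bounded diameter conjecture states that the intrinsic diameter $D_{\rm int}(M_t)$ stays bounded as $t\nearrow T$. It was proved by Gianniotis and Haslhofer [GH] for mean convex flows, by Du [Du] for flows with neck and conical singularities, and by Huang and Jiang [HJ] in general.

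The main theorem of [HJ] also bounds $\int_{M_t}|A|$, the weak $L^3$ norm of $A$, and the length of the singular set $\mathcal S_T$. Its constant $C(M_0)$ comes from blow-up arguments along one fixed flow, so its size is unknown.

**Question 1.1.** Which geometric quantity of $M_0$ controls these bounds, and at what rate?

Compactness does not answer this. Surfaces of bounded genus and entropy can have arbitrarily close sheets joined by small necks, and their flows can remain multi-sheeted over arbitrarily many scales. We answer the question in terms of the two-point curvature
$$\mu(x)=\sup_{y\in M\setminus\{x\}}\frac{2|\langle y-x,\nu(x)\rangle|}{|y-x|^2}.$$
It dominates the principal curvatures, and $1/\max\mu$ is the normal injectivity radius. For disconnected surfaces, genus and diameter are summed over the components.

**Theorem 1.2.** Suppose $M_0$ has genus at most $g$, entropy at most $\Lambda$, area $|M_0|$ and normal injectivity radius $r_0$. Put $\mathcal K=\int_{M_0}\mu\le|M_0|/r_0$. There is $C=C(g,\Lambda)$ such that:

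1. For all $0\le t<T$,
$$\int_{M_t}\mu\le C\mathcal K .$$
2. For all $0\le t<T$,
$$D_{\rm int}(M_t)+\int_{M_t}|A|\le C\mathcal K .$$
3. For $r\le\sqrt T$, the set $\mathcal S_T$ is covered by $C\mathcal K/r$ balls of radius $r$. In particular $\mathcal H^1(\mathcal S_T)\le C\mathcal K$.
4. For all $\epsilon,s>0$, the space-time measure of $\{|A|\ge s^{-1}\}$ is at most
$$C(g,\Lambda,\epsilon)\,\frac{|M_0|}{r_0}\Big(1+\frac T{r_0^2}\Big)^{\epsilon}s^3 .$$

**Remark 1.3.** Consider the marriage ring that starts from the tube of radius $r_0\ll L$ about a circle of length $L$. Its genus is one, its entropy is bounded, and $T\sim r_0^2$. The quantities $\mathcal K$, $|M_0|/r_0$, $D_{\rm int}$, $\int|A|$, $\mathcal H^1(\mathcal S_T)$ and the best constant in (4) are all comparable to $L$. So each estimate is attained up to its constant.

We deduce (1) from a local smoothing estimate, which needs only logarithmic integrability of the initial curvature.

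**Theorem 1.4.** Let $0<t<T$, $x_0\in\mathbb R^3$ and $\kappa>0$. If
$$\frac1t\int_{M_0}\log_+(\mu/\kappa)\,e^{-|y-x_0|^2/16t}\le1,$$
then $\int_{M_t\cap B_{\sqrt t}(x_0)}\mu\le C(g,\Lambda)\,\kappa t$.

The estimates persist for the almost regular flows of Bamler and Kleiner [BK].

**Theorem 1.5.** Let $\mathcal M$ be a bounded almost regular flow on $[0,T)$ starting from $M_0$ as above, and suppose its regular slices have genus at most $g$. Then (1) and (2) hold at every regular time, (3) holds for the singular set of every slice $M_t$ with $r\le\sqrt t$, and (4) holds. Moreover, the space-time singular set has parabolic Hausdorff measure
$$\mathcal H^1_P(\mathcal S)\le C(g,\Lambda,\epsilon)\,|M_0|\,r_0^{-1}(1+T/r_0^2)^\epsilon.$$

The proof has three ingredients.

The first is a two-point inequality. The evolution of $\mu$ was studied by Andrews [An], Andrews–Langford–McCoy [ALM] and Brendle [Br], and it has a source term $|A|^2$ everywhere. We replace the touching balls by oblate ellipsoids. The logarithm of the resulting function $k\sim\mu$ is a subsolution of the heat equation except where $|A|$ is comparable to $k$.

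The second is an almost monotonicity formula for Gaussian averages of $\log k$. The idea of integrating the logarithm of the sheet separation against Huisken's kernel, and of showing that minimal necks contribute little, is due to Bamler and Kleiner [BK]. Section 4 is a scale-invariant version of their strategy. For smooth flows we do not use their multiplicity one theorem, of which Sun, Wang and Xue [SWX] have given another proof.

The third is a covering argument. Below the scale at which the sheets separate, we use induction on the density as in [CHN, NV, JN, FL] and, most closely, [HJ]. A John–Nirenberg argument shows that necks rarely delay this scale. This is what makes the bound linear.

Our constants are not effective in $g$ and $\Lambda$. We do not know whether this dependence, or the $\epsilon$ in (4), can be removed. We also do not know whether the left side of (2) is at most $C(g,\Lambda)|M_0|/\sqrt t$, except when $\Lambda<2$ (Remark 6.1).

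## 2. Preliminary

### 2.1. Notations

Until the last proof, a *flow* is a smooth closed embedded mean curvature flow on $[0,T)$ with genus at most $g$ and entropy at most $\Lambda$. Its space-time track is $\mathcal M$. Constants $C,c$ depend only on $g$ and $\Lambda$ unless indicated. Time derivatives follow the normal motion, and $\square=\partial_t-\Delta$.

Points of space-time are written $X=(x,t_X)$, with distance $d(X,Y)=\max\{|x-y|,|t_X-t_Y|^{1/2}\}$ and balls $Q_r(X)$. Put $P_r(X)=B_r(x)\times[t_X-r^2,t_X]$.

Points $X_j$ with radii $r_j$ are *separated* if $d(X_i,X_j)\ge\max\{r_i,r_j\}$ for $i\ne j$. *Greedy selection* means repeatedly choosing a point of largest radius and discarding the points of its ball. It produces a separated family whose balls cover the given set.

### 2.2. Monotonicity and curvature integrals

For $\tau=t_X-t>0$ put
$$\rho_X(y,t)=\frac1{4\pi\tau}e^{-|y-x|^2/4\tau},\qquad \Phi_X=\vec H+\frac{(y-x)^\perp}{2\tau}.$$
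Huisken's formula [Hu] is
$$(\partial_t+\Delta-H^2)\rho_X=-|\Phi_X|^2\rho_X.\tag{2.1}$$
Thus $\Theta_X(r)=\int_{M_{t_X-r^2}}\rho_X$ is nondecreasing in $r$, and $1\le\Theta_X\le\Lambda$ for $X\in\overline{\mathcal M}$.

The entropy bound and Ilmanen's local Gauss–Bonnet estimate [Il, Theorems 3 and 4] give, for every time interval $I$ of length at most $r^2$,
$$|M_t\cap B_r(x)|\le Cr^2,\qquad\int_I\int_{M_t\cap B_r(x)}|A|^2\le Cr^2.\tag{2.2}$$
Summing over balls and dyadic intervals, we obtain
$$\int_{\tau_1}^{\tau_2}a_X\,d\tau\le C\Big(1+\log\frac{\tau_2}{\tau_1}\Big),\qquad\text{where } a_X(\tau)=\frac1\tau\int_{M_{t_X-\tau}}|A|^2e^{-|y-x|^2/8\tau}.\tag{2.3}$$

### 2.3. Regularity and compactness

By White's local regularity theorem [Wh], there are $\epsilon_*,c_*\in(0,1)$ with the following property. If $X\in\overline{\mathcal M}$ and $\Theta_X(r)\le1+\epsilon_*$, then in $P_{2c_*r}(X)$ the flow is a single graph, with scale-invariant bounds on all derivatives. In particular, weak convergence to a smooth flow of multiplicity one is smooth convergence, up to and including the final time. For $X\in\mathcal M$ define
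$$\mathfrak r(X)=\max\{r\le\sqrt{t_X}:\Theta_X(r)\le1+\epsilon_*\}.$$
On each slice, $\mathfrak r$ is upper semicontinuous and has a positive lower bound.

**Theorem 2.1** (Ilmanen). Let $\mathcal M^i$ be rescaled flows defined on a compact interval $I$, with
$$\int_I\int_{M^i_t\cap B_R}|\vec H+\alpha y^\perp|^2\to0\quad\text{for every }R.$$
Here either $\alpha=0$, or $\alpha=1/(2|t|)$ and $I\subset(-\infty,0)$. Along a subsequence, the area measures converge for every $t\in I$ to those of $\Sigma$, respectively $\sqrt{-t}\,\Sigma$. The surface $\Sigma$ is a smooth properly embedded minimal surface, respectively shrinker, whose components carry integer multiplicities.

This is [Il, Theorems 1 and 2, §4], where it is stated for blow-ups at a fixed point. The proof uses only the hypotheses above and is the same for $\alpha=0$. On a suitable slice $\int|A|^2$ is locally bounded, so it concentrates on a discrete set. Elsewhere, Simon's decomposition and Allard's theorem give smooth limit sheets, which are equal or disjoint by embeddedness. The isolated singularities are removable. The evolution of the area measure shows that the limit does not depend on the slice.

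Let $\lambda_1$ be the Gaussian area of the shrinking cylinder.

**Theorem 2.2.**

1. (Bernstein–Wang [BW].) There is $\delta_1>0$ such that every smooth embedded shrinker with Gaussian area within $\delta_1$ of $\lambda_1$ is a round cylinder.
2. (Colding–Minicozzi [CM, Theorem 0.5].) For each $\epsilon>0$ there is $\eta>0$ with the following property. Suppose a rescaled mean curvature flow on $[s_1,s_2]$ with entropy at most $\Lambda$ is $\eta$-close in $C^{2,\alpha}(B_{1/\eta})$ to a round cylinder during $[s_1,s_1+2]$. Suppose its Gaussian area is within $\eta$ of $\lambda_1$ at $s_1$ and at $s_2$. Then it is $\epsilon$-close in $B_4$ to the same cylinder throughout $[s_1+1,s_2]$.

## 3. Touching Ellipsoids

For $x\ne y$ in $M_t$ write $w=y-x$ and $h=\langle w,\nu(x)\rangle$, and set
$$Z(x,y)=\frac{2h}{|w|^2+h^2},\qquad k(x)=\sup_y|Z(x,y)|.$$
Then $k\le\mu\le2k$. The set $\{y\in\mathbb R^3:|Z(x,y)|>k(x)\}$ is a pair of oblate ellipsoids touching $M_t$ at $x$.

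In polar coordinates about the diagonal, $Z$ extends smoothly, with boundary values $A(e,e)$ for unit vectors $e$. So $k$ dominates the principal curvatures, and locally it is the maximum of a compact family of smooth functions. It is therefore locally Lipschitz and semiconvex in space-time, and twice differentiable almost everywhere. Since $|Z|\le2/|w|$, local regularity gives
$$k\le C/\mathfrak r(X)\quad\text{on }\mathcal M\cap P_{c_*\mathfrak r(X)}(X).\tag{3.1}$$

**Proposition 3.1.** There are absolute constants $C$ and $\epsilon_0\in(0,1)$ such that, almost everywhere, $\square\log k\le C|A|^2$, and
$$\square\log k\le-\tfrac18|\nabla\log k|^2\qquad\text{where }|A|\le\epsilon_0k.$$

*Proof.* We work at a point $(x,t)$ where $k$ is twice differentiable.

**Case 1: the supremum is attained at some $y\neq x$.** Choose the sign of $\nu$ and the scale so that $h=1$. Write $w=\nu+se_1$ with $s\ge0$, and complete $e_1$ to an orthonormal basis $e_1,e_2$ of $T_xM$. Put
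$$u=1/k,\qquad z=s^2/2,\qquad N=\sqrt{1+z^2},\qquad\alpha=\nabla_{e_1}\nu .$$
At our point $u=1+z$. The function $B=\frac12(|w|^2+h^2)-uh$ of $(x,y,t)$ is nonnegative and vanishes at our point.

Its first derivatives in $x$ give
$$\nabla u=-sv,\qquad v=e_1+z\alpha .$$
Its first derivatives in $y$ show that $se_1+(1-z)\nu$ is normal to $M_t$ at $y$. So $T_yM$ has the orthonormal basis $\tilde e_1=((1-z)e_1-s\nu)/N$, $\tilde e_2=e_2$.

Take normal coordinates at $x$ and $y$ adapted to these bases. Let $D_i=\partial_{x_i}+\partial_{y_i}$ and $\mathcal P=\partial_t-\sum D_i^2$. Then $\mathcal Pw=0$ and $\mathcal P\nu=|A|^2\nu$. With $\xi=|\tilde e_1-e_1|^2=2-2(1-z)/N$, we find
$$\mathcal P\tfrac12|w|^2=-\xi,\qquad\mathcal Ph=|A|^2+\xi\alpha_1,\qquad Dh=s(\alpha-e_1/N).$$
At the minimum,
$$0\ge\mathcal PB=-\xi-z\,\mathcal Ph-|Dh|^2-\square u+2\nabla u\cdot Dh .$$
Let $q=u/N\in[1,\sqrt2]$. Since $2s^2/N-\xi=2(q-1)$, this reads
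$$\square u\ge2(q-1)v_1-z|A|^2-2z|\alpha-e_1/N|^2-4z\,v\cdot\alpha .$$

Put $b=u\alpha$, so that $|b|\le\min\{1,|A|/k\}$ and $v=e_1+(z/u)b$. We use the identities
$$q^2-1=2zq^2/u^2,\qquad |v|^2-2v\cdot b=|e_1-b/u|^2-|b|^2.$$
They give $u^2\,\square\log u=u\square u+2z|v|^2\ge(z/u)E$, where
$$E=\frac{4q^2}{q+1}v_1-u^2|A|^2-2|b-qe_1|^2+2u(1-|b|^2)-4b_1+\frac{2|b|^2}u .$$
Since $2q^2(q-1)/(q+1)<0.7$ and $u|A|\le\sqrt2$, we have
$$E\ge2u(1-|b|^2)-0.7-C|A|/k.$$

If $|A|\le\epsilon_0k$ with $\epsilon_0$ small, then $E\ge u$. As $|v|\le2$, we get $u^2\square\log u\ge z\ge|\nabla u|^2/8$, which is the second assertion. Otherwise $E\ge-C$, and so $\square\log k\le Ck^2\le C\epsilon_0^{-2}|A|^2$.

**Case 2: the supremum is attained on the diagonal.** Then $|A|\geq k$, and we may assume $k=A_{22}$ in a principal frame. Along the geodesic in direction $e_2$ we have $Z=k+\frac s3\nabla_2A_{22}+O(s^2)$, so $\nabla_2A_{22}=0$. By the Codazzi equation, $\nabla k=k_1e_1$ with $k_1=\nabla_2A_{12}$.

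Extend the frame by radial parallel transport, and compare $k$ with its lower barrier $A(e,e)$, where $e=\cos(\gamma x_2)e_2+\sin(\gamma x_2)e_1$. The evolution equation of $A$ gives
$$\square k\le|A|^2k-4\gamma k_1+2\gamma^2(k-A_{11}).$$
Use $k-A_{11}\le2k$ and take $\gamma=k_1/2k$. Then $\square k\le|A|^2k-|\nabla k|^2/k$, that is, $\square\log k\le|A|^2$. ∎

For $\kappa>0$ let $f=\log_+(k/\kappa)$ and $\mathcal B=\{k>\kappa,\ |A|\ge\epsilon_0k\}$. Since $f$ is semiconvex, the singular part of $\Delta f$ is nonnegative. Hence, for almost every $t$ and every Lipschitz $\psi\ge0$ on $M_t$,
$$\int_{M_t}\psi\,\partial_tf+\nabla\psi\cdot\nabla f\le-\frac18\int_{M_t\setminus\mathcal B}\psi|\nabla f|^2+C\int_{M_t\cap\mathcal B}\psi|A|^2.\tag{3.2}$$

**Lemma 3.2.** There is $\eta_0>0$ with the following property. If $|M_t\cap B_{1/\eta_0}\cap\{k>\eta_0\}|\le\eta_0$, then $\Theta_{(x,t+1)}(1)\le1+\epsilon_*$ for all $|x|\le1$.

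*Proof.* Take surfaces $M_i$ satisfying the hypothesis with $\eta_0=1/i$, and put $E_i=M_i\cap\{k\le1/i\}$. Along a subsequence, the area measures of $M_i$ and of $E_i$ have a common limit $m$. We may assume $m\ne0$. For $p\in E_i$ and $y\in M_i$,
$$|\langle y-p,\nu(p)\rangle|\le|y-p|^2/i .$$
So every limit of affine tangent planes at bounded points of $E_i$ contains $\operatorname{spt}m$. By (2.2), $m$ is not supported on a line, so this limit plane $P$ is unique.

The same inequality now shows that $E_i\cap B_R$ lies in a graph over $P$ whose Lipschitz constant tends to $0$. Thus $m\le\mathcal H^2|_P$, and the Gaussian areas have upper limit at most $1$. ∎

## 4. Necks and Multiplicity

In this section we show that the source in (3.2) is almost negligible. We then locate a scale below which the flow has multiplicity one.

### 4.1. Quiet points

A point $X\in\mathcal M$ is *$\delta$-quiet* if $r=\mathfrak r(X)\le\delta\sqrt{t_X}$ and $\iint_{P_{r/\delta}(X)}H^2\le\delta r^2$.

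**Lemma 4.1.** There are $\delta_0,c_0>0$ such that the following holds for every $\delta_0$-quiet point $X=(x,t)$, with $r=\mathfrak r(X)$.

1. $k(X)\ge c_0/r$.
2. If $|A|\ge\epsilon_0k$ at $X$, then $\int_{M_t\cap B_r(x)}|A|^2\ge c_0$.
3. For every $R$ there is $C_R$, and for every $R$ and $\epsilon$ there is $\delta\le\delta_0$, such that the following holds. If $X$ is $\delta$-quiet and $|A|\ge\epsilon_0k$ at $X$, then on $M_t\cap B_{Rr}(x)$, wherever the derivatives exist,
$$k\ge\frac1{C_Rr},\qquad|\nabla\log k|\le\frac{C_R}r,\qquad|\partial_t\log k|\le\frac\epsilon{r^2}.$$

*Proof.* Each assertion is proved by contradiction. Take $\delta_i$-quiet points $X_i$ with $\delta_i\to0$, and rescale so that $X_i=0$ and $r=1$. By Theorem 2.1, the flows converge for $t\le0$ to a static minimal surface $\Sigma$ with $\Theta_0(1)=1+\epsilon_*$. Near the origin the convergence is smooth, so the component $\Sigma_0$ through the origin has multiplicity one.

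As $\Theta_0(1)>1$, some point of $\Sigma$ lies off $T_0\Sigma_0$. Hence $\liminf k(X_i)>0$, which proves (1).

If $|A|\ge\epsilon_0k$ at $X_i$, then $A\ne0$ at the origin of $\Sigma_0$, which proves (2). Two disjoint proper connected minimal surfaces in $\mathbb R^3$ are parallel planes [HM], so in this case $\Sigma=\Sigma_0$. The convergence is then smooth on compact subsets of $\mathbb R^3\times(-\infty,0]$.

Since $\Sigma$ lies in none of its tangent planes, $k$ has a uniform positive lower bound on $B_R$. Since $|Z|\le2/|w|$, the supremum defining $k$ there is attained in a fixed bounded set. On that set the functions $Z$ converge smoothly to a limit independent of time. This proves (3). ∎

Points that are not quiet are controlled by the density drop.

**Lemma 4.2.** Given $\delta\in(0,1)$ and $L\ge1$, there are $\theta,C'>0$ with the following property. Fix $X$ and $0<\tau_1\le\tau_2\le t_X/2$. Let $\mathcal N$ be the set of points $Y=(y,t_X-\tau)\in\mathcal M$ that are not $\delta$-quiet and satisfy
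$$\tau\in[\tau_1,\tau_2],\qquad |y-x|\le L\sqrt\tau,\qquad \mathfrak r(Y)\le\theta\sqrt\tau.$$
Then
$$\iint_{\mathcal N}|A|^2\rho_X+\sup_t\int_{\mathcal N\cap M_t}\rho_X\le C'\big(\Theta_X(\sqrt{2\tau_2})-\Theta_X(\sqrt{\tau_1})\big).$$

*Proof.* For $Y\in\mathcal N$ put $\ell=\mathfrak r(Y)/\delta$. If $\theta\le\delta$, then $\iint_{P_\ell(Y)}H^2>\delta^3\ell^2$. On the other hand,
$$\iint_{P_\ell(Y)}|\Phi_X-\vec H|^2\le CL^2\ell^4/\tau\le\delta^3\ell^2/4$$
when $\theta$ is small. Therefore $\iint_{P_\ell(Y)}|\Phi_X|^2\rho_X\ge c(\delta,L)\,\ell^2/\tau$.

Choose disjoint balls $Q_{\ell_j}(Y_j)$ such that the balls $Q_{5\ell_j}(Y_j)$ cover $\mathcal N$, and write $\tau^{(j)}=t_X-t_{Y_j}$. By (2.1), $\sum\ell_j^2/\tau^{(j)}$ is at most a constant times the density drop. By (2.2), each enlarged ball contributes at most $C\ell_j^2/\tau^{(j)}$ to the left side. ∎

**Lemma 4.3.** Consider flows with points $X_i$ and scales $s_i$ such that $2s_i^2\le t_{X_i}$ and $\Theta_{X_i}(\sqrt2s_i)-\Theta_{X_i}(s_i/2)\to0$. Rescale so that $X_i=0$ and $s_i=1$, and pass to a limit shrinker $\Sigma$ by Theorem 2.1. Then one of the following holds.

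(a) $\Sigma$ has multiplicity one, and the convergence is locally smooth.

(b) For every $\kappa$, we have $\liminf_i\int_{M^i_{-1}\cap\{k\ge\kappa\}}\rho_0\ge2$.

*Proof.* Suppose a component $\Sigma'$ has multiplicity at least two. Let $O$ be a bounded open set with $\overline O\cap\Sigma\subset\Sigma'$. At points of $\overline O$ at time $-1$, the density of the limit flow is either $0$ or at least $2$. Hence $\mathfrak r\to0$ uniformly on $M^i_{-1}\cap O$.

By Lemma 4.1(1), $k\to\infty$ uniformly on the $\delta_0$-quiet points of this set. By Lemma 4.2, the area of the other points tends to $0$. Now exhaust $\Sigma'$, whose Gaussian area without multiplicity is at least $1$. ∎

### 4.2. Almost monotonicity

For $X\in\mathcal M$ and $f=\log_+(k/\kappa)$, define
$$U_X(\tau,\kappa)=\int_{M_{t_X-\tau}}f\rho_X,\qquad V_X(\tau,\kappa)=\int_{M_{t_X-\tau}}f\,\frac{|y-x|^2}\tau\,\rho_X .$$

**Proposition 4.4.** Let $0<\tau_1\le\tau_2\le t_X$, and suppress $X$ and $\kappa$ from the notation. Then
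$$U(\tau_1)\le U(\tau_2)+C\int_{\tau_1}^{\tau_2}a,\tag{4.1}$$
$$V(\tau_1)\le\frac{\tau_1}{\tau_2}V(\tau_2)+8\sup_{[\tau_1,\tau_2]}U+C.\tag{4.2}$$
For every $\beta>0$ there is $C_\beta$ such that, if $\tau_1\ge\kappa^{-2}$, then
$$U(\tau_1)\le U(\tau_2)+\beta\int_{\tau_1}^{\tau_2}a+C_\beta.\tag{4.3}$$

*Proof.* Assume $x=0$. By (2.1),
$$\frac{dU}{dt}\le\int\rho\,\partial_tf+\nabla\rho\cdot\nabla f,\tag{4.4}$$
and (3.2) gives (4.1).

For $W=|y|^2/\tau$, a direct computation gives
$$(\partial_t+\Delta-H^2)(W\rho)=\Big(\frac{4-W+4\langle y,\Phi\rangle}\tau-W|\Phi|^2\Big)\rho\le\frac{8-W}\tau\rho .$$
With (3.2), this yields $dV/dt\le(8U-V)/\tau+Ca$. Integrating the derivative of $V/\tau$ and using (2.3) proves (4.2).

For (4.3) we choose constants in the following order: $R$ large, then $L$ large and $\epsilon$ small, then $\delta$ from Lemma 4.1(3), and finally $K$ large. By (4.1) and (2.3), the ranges $\tau\le K^2\kappa^{-2}$ and $\tau\ge t_X/2$ contribute at most $C(1+\log K)$. Fix a time outside these ranges at which (3.2) holds. By (3.1), $\mathfrak r\le C\sqrt\tau/K$ on $\mathcal B$.

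Let $\mathcal B_q$ be the set of $\delta$-quiet points of $\mathcal B\cap B_{L\sqrt\tau}$ at this time. Choose finitely many $y_j\in\mathcal B_q$, with $r_j=\mathfrak r(y_j,t)$, such that the balls $B_{r_j}(y_j)$ are disjoint and the balls $B_{5r_j}(y_j)$ cover $\mathcal B_q$.

For large $K$, the kernel $\rho$ is within a factor $2$ of $\rho(y_j)$ on $B^j=B_{Rr_j}(y_j)$, and $|\nabla\rho|\le\epsilon\rho(y_j)/r_j$ there. Lemma 4.1(2) gives
$$\sum_j\rho(y_j)\le C\int|A|^2\rho\le Ca .$$
Define the logarithmic cutoff
$$\zeta=\min_j\min\Big\{1,\frac{\log_+(|y-y_j|/5r_j)}{\log(R/5)}\Big\}.$$
It vanishes on $\mathcal B_q$ and equals $1$ outside $\bigcup B^j$. By (2.2), $\int|\nabla\zeta|^2\rho\le Ca/\log R$.

The right side of (4.4) equals $I_1+I_2+I_3$, where
$$
\begin{aligned}
I_1&=\int\zeta^2\rho\,\partial_tf+\nabla(\zeta^2\rho)\cdot\nabla f\le-\frac18\int_{M_t\setminus\mathcal B}\zeta^2|\nabla f|^2\rho+C\int_{\mathcal B\setminus\mathcal B_q}|A|^2\rho,\\
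I_2&=\int(1-\zeta^2)(\rho\,\partial_tf+\nabla\rho\cdot\nabla f)\le C_R\,\epsilon\,a,\\
I_3&=-2\int\zeta\rho\,\nabla\zeta\cdot\nabla f\le\frac18\int_{\bigcup B^j}\zeta^2|\nabla f|^2\rho+\frac{Ca}{\log R}.
\end{aligned}
$$
Here we used (3.2) for $I_1$ and Lemma 4.1(3) for $I_2$. The same lemma gives $|\nabla f|\le C_Rk\le C_R|A|/\epsilon_0$ on $\mathcal B\cap B^j$. Hence
$$\frac{dU}{dt}\le\Big(\frac C{\log R}+C_R\epsilon\Big)a+C_R\int_{\mathcal B\setminus\mathcal B_q}|A|^2\rho .$$

The part of the last integral outside $B_{L\sqrt\tau}$ is at most $e^{-L^2/8}a$. For large $K$, the remaining part lies in the set $\mathcal N$ of Lemma 4.2, so its time integral is at most $C'\Lambda$. Choosing $R$, $L$ and $\epsilon$ so that the total coefficient of $a$ is at most $\beta$ proves (4.3). ∎

### 4.3. Separation of sheets

Write $G_X(\tau)=U_X(\tau,\tau^{-1/2})$.

**Proposition 4.5.** There is $\Gamma_*=\Gamma_*(g,\Lambda)$ with the following property. If $\tau_0\le t_X/2$ and both $U_X(\tau_0,\tau_0^{-1/2})$ and $V_X(\tau_0,\tau_0^{-1/2})$ are at most $\Gamma$, then
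$$G_X(\tau)\le\Gamma_*\qquad\text{for all }\tau\le e^{-8\Gamma}\tau_0.$$

*Proof.* By (2.3), we can fix $\beta$ so that the error in (4.3) is at most $\frac1{16}\log(\tau_2/\tau_1)+C$. For a large constant $J$, put $\tau_n=e^{-2Jn}\tau_0$, $\kappa_n=\tau_n^{-1/2}$, and
$$u_n=U(\tau_n,\kappa_n),\qquad v_n=V(\tau_n,\kappa_n),\qquad m_n=\int_{M_{t_X-\tau_n}\cap\{k\ge\kappa_{n+1}\}}\rho_X .$$
Raising the level from $\kappa_n$ to $\kappa_{n+1}$ lowers $U(\tau_n,\cdot)$ by at least $Jm_n$. So (4.3) and (4.2) give
$$\sup_{[\tau_{n+1},\tau_n]}U(\cdot,\kappa_{n+1})\le u_n-Jm_n+\frac J4,\qquad v_{n+1}\le\frac{v_n}2+8u_n+3J.\tag{4.5}$$

Call $n$ *good* if $\Theta_X(\sqrt{2\tau_n})-\Theta_X(\sqrt{\tau_n}/2)\le\eta$. At most $\Lambda/\eta$ indices are not good. By Lemma 4.3, we can fix $\eta=\eta(J)<1$ such that for good $n$, either $m_n\ge1$, or $k\le\kappa_n/\eta$ on $M_{t_X-\tau_n}\cap B_{7\sqrt{\tau_n}}(x)$. In the second case,
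$$u_n\le\Lambda\log(1/\eta)+v_n/49.\tag{4.6}$$

Let $b_*=4\Lambda\log(1/\eta)+4J$ and $b_0=\max\{\Gamma,b_*\}$. Set $b_{n+1}=\max\{b_n-J/4,b_*\}$ if $n$ is good, and $b_{n+1}=b_n+J/4$ otherwise. We claim that $u_n\le b_n$ and $v_n\le20b_n$ for all $n$.

Assume this for $n$. Then $v_{n+1}\le18b_n+3J\le20(b_n-J/4)$. If $n$ is not good, or if $m_n\ge1$, the bound for $u_{n+1}$ follows from (4.5). Otherwise (4.6) gives $u_n\le\frac23b_n$, so $u_{n+1}\le b_n-J/4$. This proves the claim.

By construction, $b_n\le\max\{b_*,\Gamma-nJ/4\}+J\Lambda/\eta$. For $\tau\in[\tau_{n+1},\tau_n]$ we have
$$G(\tau)\le U(\tau,\kappa_{n+1})+J\Lambda\le b_n+J/4+J\Lambda.$$
If also $\tau\le e^{-8\Gamma}\tau_0$, then $\Gamma-nJ/4\le J/4$. The proposition follows. ∎

We call $X\in\mathcal M$ *simple below scale $R$* if $2R^2\le t_X$ and $G_X(\tau)\le\Gamma_*$ for all $\tau\le R^2$. Alternative (b) of Lemma 4.3 forces $G\to\infty$, so it cannot occur at such points and scales.

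## 5. Main Covering Theorems

We prove two covering theorems. The first bounds the one-dimensional content of the high curvature region near simple points. The second controls the error term in (4.3).

Call $X$ *$(\lambda,\eta)$-pinched at scale $s$* if it is simple below scale $s/\eta$ and
$$\max\{\lambda-\eta,1+\epsilon_*\}\le\Theta_X(\eta s)\le\Theta_X(s/\eta)\le\lambda .$$

**Lemma 5.1.** There is $\eta\in(0,c_*)$ such that the following holds for $(\lambda,\eta)$-pinched points.

1. If $X$ is pinched at scale $s$, then $\iint_{P_{s/\eta}(X)}|A|^2\ge\eta s^2$.
2. If distinct points $X,Y$ are both pinched at scale $d(X,Y)$, then $|\lambda-\lambda_1|\le\delta_1$.
3. Suppose $|\lambda-\lambda_1|\le\delta_1$ and $Y$ is pinched at all scales in $[\sigma,R]$. Then there is a line $L_Y$ through the origin with the following property. For $s\in[\sigma,R]$, every $X\in\mathcal M\cap Q_s(Y)$ with $t_X=t_Y$ or $\mathfrak r(X)\le\eta s$ lies within distance $10^{-3}s$ of $(y+L_Y)\times\{t_Y\}$. The lines of two such points $Y$ at distance at most $R$ make an angle of at most $10^{-3}$.

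*Proof.* Let $\eta\to0$, and rescale about a pinched point at a pinched scale. By Lemma 4.3, the flows converge smoothly for $t<0$ to a shrinker $\Sigma$ of multiplicity one, with Gaussian area $\lim\lambda>1$. So $\Sigma$ is not flat, which proves (1).

For (2), assume $t_Y\le t_X$ and rescale about $X$. The limit of $Y$ has constant density greater than $1$, so its time coordinate is $0$. The limit flow is then self-similar about two distinct points at time $0$, and $\Sigma$ splits off a line. By [AL], $\Sigma$ is the round cylinder, so $\lambda\to\lambda_1$.

In (3), $\Sigma$ is a cylinder by Theorem 2.2(1), and $\lambda\to\lambda_1$. Let $L_Y$ be the axis of an approximating cylinder at scale $R$. By Theorem 2.2(2), the axes at all scales in $[\sigma,R]$ are uniformly close to $L_Y$. Two points at distance at most $R$ see the same limit cylinder at scale $R$, which gives the last assertion.

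Finally, let $X_\infty=(x_\infty,t_\infty)$ be a limit of points $X$ as in (3). If $t_\infty<0$, then $\mathfrak r(X)\to0$, contradicting smooth convergence. If $t_\infty>0$, or if $t_\infty=0$ and $x_\infty$ is off the axis, then $\Theta_{X_\infty}(r)\to0$ as $r^2\downarrow t_\infty$. This contradicts $\Theta_X\ge1$. ∎

We fix this $\eta$ from now on.

**Theorem 5.2** (Packing). Let $E\subset\mathcal M$ be a finite set of diameter at most $R/100$, whose points are simple below scale $R/\eta$. Suppose $E$ is separated with radii satisfying $c_*\mathfrak r(X)\le r_X\le R$. Suppose also that either all points of $E$ have the same time, or all have the same radius. Then
$$\sum_{X\in E}r_X\le CR.$$

*Proof.* We prove this under the additional assumption that $\Theta_X(R/\eta)\le\lambda$ on $E$, by induction on $\lambda\le\Lambda$ in steps of $\eta$. If $\lambda<1+\epsilon_*$, then $E$ is empty. Assume the result for $\lambda-\eta$.

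Let $\sigma(X)$ be the least $s\in[r_X/\eta^2,R]$ with $\Theta_X(\eta s)\ge\lambda-\eta$, and put $\sigma(X)=R$ if there is none. If $\sigma(X)<R$, then $X$ is pinched at all scales in $[\sigma(X),R]$. Define
$$s(X)=\min_{Y\in E}\max\{d(X,Y),\sigma(Y)\}.$$
This function is $1$-Lipschitz, and $r_X\le s(X)\le\sigma(X)$. Select points $X_j$ greedily with radii $s_j/10$, where $s_j=s(X_j)$.

On $E\cap Q_{s_j/10}(X_j)$ we have $\sigma>s_j/2$ and $r_X\le2s_j$. Put $R'=\eta^2s_j/2$. By separation, at most $C$ of these points have $r_X>R'$. The others satisfy $\Theta_X(R'/\eta)<\lambda-\eta$. Divide them into $C$ sets of diameter at most $R'/100$, and apply the induction hypothesis. This gives $\sum_Er_X\le C\sum s_j$. It remains to show that $\sum s_j\le CR$.

**Case 1: $|\lambda-\lambda_1|>\delta_1$.** By Lemma 5.1(2), $d(X,Y)\le\max\{\sigma(X),\sigma(Y)\}$ for all $X,Y\in E$. Let $Y_0$ minimize $\sigma$. Then $\sigma(Y)\ge d(Y,Y_0)$ for all $Y$, and so $s(X)\ge d(X,Y_0)/2$. By separation, at most $C$ of the $s_j$ lie in any dyadic range. Hence $\sum s_j\le CR$.

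**Case 2: $|\lambda-\lambda_1|\le\delta_1$.** Let $i\ne j$ and $d=d(X_i,X_j)$. Since $s_j\le10d$, there is $Y\in E$ with $d(X_j,Y)\le10d$ and $\sigma(Y)\le10d<R$.

Lemma 5.1(3) applies to $X_i$ and $X_j$ at scale $12d$. Indeed, either the times agree, or the radii agree and then $\mathfrak r\le r_Y/c_*\le\eta\sigma(Y)$ at both points. All the lines $L_Y$ are within angle $10^{-3}$ of one unit vector $e$. Therefore
$$|\langle x_i-x_j,e\rangle|\ge d/2\ge\max\{s_i,s_j\}/20 .$$
Projecting to $\mathbb Re$ gives $\sum s_j\le CR$. ∎

For the second theorem assume $T>1$. For $x\in M_1$ and $s\le r\le1$, write
$$S(x;s,r)=\int_{s^2}^{r^2}a_{(x,1)}\,d\tau.$$
Differentiating the Gaussian weight in $x$ and using (2.2) on dyadic time intervals, we get
$$|S(x;s,r)-S(x';s,r)|\le C\quad\text{if }|x-x'|\le s.\tag{5.1}$$

**Theorem 5.3** (Exponential counting). There is $\gamma>0$ such that, for all $\ell\le1$ and every $\ell$-separated set $E\subset M_1\cap \overline{B_1(x_0)}$,
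$$\sum_{x\in E}\ell^2e^{\gamma S(x;\ell,1)}\le C .$$

*Proof.* We first show that for $x\in M_1$ and $s\le1$,
$$|M_1\cap B_{s/2}(x)|+\iint_{P_{s/2}(x,1)}H^2\ge cs^2.\tag{5.2}$$
Since $\Theta\ge1$, (2.2) gives $|M_{1-\theta^2s^2}\cap B_{s/4}(x)|\ge\theta^2s^2$ for a small constant $\theta$. If $\psi$ is a cutoff between $B_{s/4}(x)$ and $B_{s/2}(x)$, then
$$\frac d{dt}\int\psi=\int\nabla\psi\cdot\vec H-\psi H^2\ge-\frac12-C\int_{B_{s/2}(x)}H^2.$$
Integrating in time proves (5.2).

Now let $x_j\in M_1\cap\overline{B_r(x_0)}$ be separated with radii $s_j\le r\le1$. Summing (5.2) and using (2.2) gives $\sum s_j^2\le Cr^2$. Applied on balls of radius $\sqrt\tau$, this shows that for $\tau\le r^2$,
$$\sum_{s_j^2\le\tau}\frac{s_j^2}\tau e^{-|y-x_j|^2/8\tau}\le Ce^{-|y-x_0|^2/32r^2}.$$
Multiply by $|A|^2$, integrate over $\tau\le r^2$, and use (2.2). We obtain
$$\sum_js_j^2\,S(x_j;s_j,r)\le C_0r^2.\tag{5.3}$$

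Fix $\ell$. Let $n(\xi)$ be the supremum of $\ell^2\#E/r^2$ over all $r\in[\ell,1]$, all $x_0$, and all $\ell$-separated sets $E\subset M_1\cap\overline{B_r(x_0)}$ on which $S(\cdot\,;\ell,r)\ge\xi$. We have shown that $n\le C$.

Given such a set with $\xi\ge2C_0$, choose $s_x\in[\ell,r]$ with $S(x;s_x,r)=2C_0$ for each $x\in E$. Select points $x_j$ greedily with these radii. By (5.3), $\sum s_j^2\le r^2/2$. By (5.1), $S(\cdot\,;\ell,s_j)\ge\xi-C$ on $E\cap B_{s_j}(x_j)$. Hence $n(\xi)\le\frac12n(\xi-C)$. So $n$ decays exponentially, and the theorem follows. ∎

## 6. Proof of Main Theorems

*Proof of Theorem 1.4.* Normalize so that $t=1$ and $x_0=0$. Since $k\le\mu\le2k$, it suffices to estimate $k$. For $X=(x,1)\in\mathcal M$ with $|x|\le1$, the hypothesis gives
$$U_X(1,\kappa)+V_X(1,\kappa)\le C.$$

Suppose first that $\kappa\le\kappa_0$ for a small constant $\kappa_0$. By Chebyshev's inequality, Lemma 3.2 applies to $M_0$, so $\mathfrak r(X)=1$. Then $|A|\le C$ in $P_{c_*}(X)$. Outside this set, the weight in $a_X$ is at most $Ce^{-|y-x|^2/16}$. Hence $\int_0^1a_X\le C$ by (2.2). Letting $\tau_1\to0$ in (4.1) gives $k(X)\le C\kappa$, and the conclusion follows.

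If $\kappa>\kappa_0$, we may increase $\kappa$ by a bounded factor and assume $\kappa\ge2$. Put $\ell=1/\kappa$ and $\beta=\gamma/64$. Let $E$ be a maximal $\ell$-separated subset of $M_1\cap\overline{B_1}$. For $z\in E$, put $F_z=M_1\cap\overline{B_1}\cap\overline{B_\ell(z)}$.

By (4.3), (4.2) and (5.1), every $X=(x,1)$ with $x\in F_z$ satisfies
$$\max\{U_X(\ell^2,\kappa),V_X(\ell^2,\kappa)\}\le\Gamma_z:=C+8\beta S(z;\ell,1).$$
By Proposition 4.5, these points are simple below scale $R/\eta$, where $R=\eta e^{-4\Gamma_z}\ell$.

Cover $F_z$ by $C(\ell/R)^3$ compact subsets $F$ of diameter at most $R/100$. We claim that $\int_Fk\le CR$ for each of them. If some point of $F$ has $c_*\mathfrak r\ge R$, this follows from (3.1) and (2.2). Otherwise, select points $X_j\in F$ greedily with radii $r_j=c_*\mathfrak r(X_j)$. By (3.1), (2.2) and Theorem 5.2,
$$\int_Fk\le C\sum r_j\le CR.$$
It follows that
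$$\int_{F_z}k\le C\ell(\ell/R)^2\le C\ell\,e^{\gamma S(z;\ell,1)} .$$
Summing over $z$ and using Theorem 5.3, we conclude that $\int_{M_1\cap B_1}k\le C/\ell=C\kappa$. ∎

*Proof of Theorem 1.2.* Since $\log_+u\le u$, Theorem 1.4 applies with
$$\kappa=t^{-1}\int_{M_0}\mu\,e^{-|y-x_0|^2/16t}.$$
Summing over $x_0$ in a lattice of spacing $\sqrt t$ proves (1). Part (2) follows from $|A|\le\sqrt2\mu$ and Topping's inequality $D_{\rm int}\le C\int|H|$ [To].

If $x\in\mathcal S_T$ and $r\le\sqrt T$, then $\Theta_{(x,T)}(r)>1+\epsilon_*$. By Lemma 3.2,
$$\int_{M_{T-r^2}\cap B_{r/\eta_0}(x)}k\ge\eta_0^2r .$$
By (1), an $r$-separated subset of $\mathcal S_T$ therefore has at most $C\mathcal K/r$ points. This proves (3).

We turn to (4). Since $\Theta\ge1$, we have $4\pi T\le|M_0|$. The Gauss–Bonnet theorem then gives
$$\iint|A|^2\le|M_0|+8\pi gT\le C|M_0|.\tag{6.1}$$
By the maximum principle, $|A|\le2/r_0$ for $t\le r_0^2/8$.

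For $t_X\ge r_0^2/8$ and $\kappa=4/r_0$, both $U_X(t_X,\kappa)$ and $V_X(t_X,\kappa)$ vanish. By Proposition 4.4 and (2.3), their values at $\tau=\kappa^{-2}$ are at most $C_\beta+C\beta\log(1+T/r_0^2)$. Choose $\beta$ small in terms of $\epsilon$. By Proposition 4.5, all these points are simple below scale $R/\eta$, where
$$R=c(g,\Lambda,\epsilon)\,r_0\,(1+T/r_0^2)^{-\epsilon}\le r_0.$$
It suffices to bound the measure of $\Omega_s=\{|A|\ge s^{-1}\}$ by $C|M_0|s^3/R$. For $s\ge c_1R$, where $c_1$ is a small constant, this follows from (6.1).

Let $s<c_1R$. Every $X\in\Omega_s$ has $t_X\ge r_0^2/8$ and $\mathfrak r(X)\le Cs$. By monotonicity, the density drop across $[\eta^{2m+2}R,\eta^{2m}R]$ is at most $\eta$ for some $m\le\Lambda/\eta$. If $c_1$ is small, $X$ is then pinched at scale $\eta^{2m+1}R$, and Lemma 5.1(1) gives $\iint_{P_R(X)}|A|^2\ge cR^2$.

By (6.1), $\Omega_s$ is covered by $C|M_0|/R^2$ subsets of diameter at most $R/100$. By Theorem 5.2 with equal radii, each subset is covered by $CR/s$ parabolic balls of radius $Cs$. The flow has measure at most $Cs^4$ in each such ball. This proves (4). ∎

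**Remark 6.1.** If $\Lambda<2$, alternative (b) of Lemma 4.3 never occurs, so Section 5 needs no bound on $G$. The estimate for $\int_Fk$ above then holds with $R=c\sqrt t$. Since $\Theta\ge1$, the slice $M_t$ is covered by $C|M_0|/t$ balls of radius $\sqrt t$. Hence $\int_{M_t}\mu\le C|M_0|/\sqrt t$.

*Proof of Theorem 1.5.* We use the following facts from [BK].

- An almost regular flow is a weak set flow and the support of a unit-regular Brakke flow, and almost every time is regular.
- Its singular set $\mathcal S$ has parabolic Minkowski dimension at most $1$ (Theorem 1.9(a)).
- Its local scale function satisfies $\iint r_{\rm loc}^{-2}<\infty$ on compact time intervals (Theorem 1.7(a)).

At regular points, define $k$ by the supremum over the whole slice. The function $r_{\rm loc}$ controls both the curvature and the normal injectivity radius, so $k\le C/r_{\rm loc}$. Hence $f=\log_+(k/\kappa)$ lies in $L^p$ for every $p<\infty$.

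**Step 1: integration across singular times.** Near a regular point, $f$ is semiconvex in space, locally uniformly in time. We claim that also $f(x,t+s)\le f(x,t)+Cs$ locally, for small $s>0$.

For $y$ near $x$, the required bound on $Z$ follows from smoothness. For the remaining $y$, note that the two ellipsoids at $(x,t)$ are unions of balls of a definite radius, disjoint from $M_t$. By avoidance, $M_{t+s}$ enters them to depth at most $Cs$. Since $Z$ is Lipschitz away from the diagonal, the claim follows.

Thus $\partial_tf$ is locally a measure with nonpositive singular part. Proposition 3.1 holds at regular times, so $\square f\le C|A|^2$ as measures on the whole regular part.

Let $\chi_r$ be a standard cutoff that vanishes near $\mathcal S$ and equals $1$ outside $Q_{r}(\mathcal S)$. The flow has measure at most $r^{3-o(1)}$ in $Q_r(\mathcal S)$. By Hölder's inequality,
$$\iint_{Q_r(\mathcal S)}(1+f)(r^{-2}+r^{-1}|H|)\to0\qquad\text{as }r\to0.$$
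Now test with $\chi_r\psi$, where $\psi\ge0$ is smooth on space-time, and let $r\to0$. For regular times $t_1<t_2$ we obtain
$$\int_{M_{t_2}}f\psi-\int_{M_{t_1}}f\psi\le\int_{t_1}^{t_2}\Big(\frac d{dt}\int_{M_t}f\psi\Big)dt,$$
where the integrand is taken at regular times. With $1$ in place of $f$, the same argument gives equality.

**Step 2: the remaining arguments.** The estimates (2.2) follow from Brakke's inequality and the local Gauss–Bonnet estimate at regular times. Local regularity holds by unit regularity, with $\mathfrak r=0$ on $\mathcal S$. The equality in Step 1 gives the evolution of the area measure used in Theorem 2.1 and in (5.2). The inequality in Step 1 allows us to integrate the differential inequalities of Proposition 4.4 between regular times.

All other arguments involve $k$ only on individual slices, which we take to be regular:

- The functions $U,V,G$ are evaluated only at regular times.
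- In Lemma 4.3, the time $-1$ is replaced by regular times tending to $-1$.
- Whenever Proposition 4.5 is applied, we first increase $\kappa$ slightly so that the countably many times $t_X-\tau_n$ are regular.
- In the proof of (3), we replace $r$ by some $r'\in[r/2,r]$ for which $t-r'^2$ is regular.

This proves (1)–(4). The covering in the proof of (4) applies to all points with $t_X\geq r_0^2/8$ and $\mathfrak r\le Cs$, and hence to $\mathcal S$. It uses $C|M_0|/(Rs)$ parabolic balls of radius $Cs$. Letting $s\to0$ gives the bound for $\mathcal H^1_P(\mathcal S)$. ∎

## References

[AL] U. Abresch and J. Langer, *The normalized curve shortening flow and homothetic solutions*, J. Differential Geom. 23 (1986).

[An] B. Andrews, *Noncollapsing in mean-convex mean curvature flow*, Geom. Topol. 16 (2012).

[ALM] B. Andrews, M. Langford and J. McCoy, *Non-collapsing in fully non-linear curvature flows*, Ann. Inst. H. Poincaré Anal. Non Linéaire 30 (2013).

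[BK] R. Bamler and B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.

[BW] J. Bernstein and L. Wang, *A topological property of asymptotically conical self-shrinkers of small entropy*, Duke Math. J. 166 (2017).

[Br] S. Brendle, *A sharp bound for the inscribed radius under mean curvature flow*, Invent. Math. 202 (2015).

[CHN] J. Cheeger, R. Haslhofer and A. Naber, *Quantitative stratification and the regularity of mean curvature flow*, Geom. Funct. Anal. 23 (2013).

[CM] T. H. Colding and W. P. Minicozzi II, *Quantitative uniqueness for mean curvature flow*, arXiv:2502.03634.

[Du] W. Du, *Bounded diameter under mean curvature flow*, arXiv:2004.03769.

[FL] H. Fang and Y. Li, *Volume estimates for the singular sets of mean curvature flows*, preprint, 2025.

[GH] P. Gianniotis and R. Haslhofer, *Diameter and curvature control under mean curvature flow*, arXiv:1710.10347.

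[HM] D. Hoffman and W. H. Meeks III, *The strong halfspace theorem for minimal surfaces*, Invent. Math. 101 (1990).

[HJ] Y. Huang and W. Jiang, *The bounded diameter conjecture and sharp geometric estimates for mean curvature flow*, arXiv:2510.17060.

[Hu] G. Huisken, *Asymptotic behavior for singularities of the mean curvature flow*, J. Differential Geom. 31 (1990).

[Il] T. Ilmanen, *Singularities of mean curvature flow of surfaces*, preprint, 1995; arXiv:2601.21133.

[JN] W. Jiang and A. Naber, *$L^2$ curvature bounds on manifolds with bounded Ricci curvature*, Ann. of Math. 193 (2021).

[NV] A. Naber and D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[SWX] A. Sun, Z. Wang and J. Xue, *Multiplicity one for mean curvature flow of surfaces at the first singular time*, arXiv:2612.16874.

[To] P. Topping, *Relating diameter and mean curvature for submanifolds of Euclidean space*, Comment. Math. Helv. 83 (2008).

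[Wh] B. White, *A local regularity theorem for mean curvature flow*, Ann. of Math. 161 (2005).
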